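\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}

\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}

\begin{document}

\title{Sheared Products of Foldable Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  The product of a foldable surface with a path or a cycle is sheared in such a way that it has few
  vertices and any two of its cells meet in a common face.  For each $d\ge3$ this yields cubical
  $d$-spheres with at most $n$ vertices and $\Omega(n^2)$ facets, which determines the order of
  magnitude in the upper bound problem for cubical spheres.  The same construction gives
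  $3$-spheres that are asymptotically fatter than all convex $4$-polytopes.
\end{abstract}

\maketitle

\section{Introduction}

A regular CW complex is \emph{strongly regular} if the intersection of any two of its cells is a
cell.  Cells are always closed, and the empty set counts as a cell.  A strongly regular complex is
\emph{cubical} if each cell has the face lattice of a cube.  We write $f_k$ for the number of
$k$-cells.  The \emph{fatness} of a strongly regular $3$-sphere is the quotient
$(f_1+f_2)/(f_0+f_3)$.  Boundaries of convex polytopes are the standard examples of strongly regular
spheres.

The Upper Bound Theorem gives the largest number of facets of a simplicial sphere with $n$ vertices.
For cubical spheres Kalai conjectured that the neighborly ones are extremal; see Babson, Billera,
and Chan~\cite{BBC}.  In fixed dimension these have $n(\log n)^{O(1)}$ facets.  Joswig and
Ziegler~\cite{JZ} found a counterexample with $64$ vertices.  More recently Avvakumov and
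Hubard~\cite{AH} constructed cubical $d$-spheres with $\Omega(n^{5/4})$ facets for each $d\ge3$.
This is the best lower bound known to us.  Counting diagonals gives the upper bound $O(n^2)$, and
the problem is to find the true order of growth.

A second question concerns $3$-spheres with arbitrary cells; see Ziegler~\cite{Z}.  Put $N=f_0+f_3$.
By a result of Edelsbrunner and Sharir~\cite{ES} the fatness of a convex $4$-polytope is
$O(N^{1/3})$.  Eppstein, Kuperberg, and Ziegler~\cite{EKZ} constructed strongly regular $3$-spheres
of fatness $\Omega(N^{1/12})$.  These bounds leave open whether spheres can be fatter than
polytopes.  By computer enumeration Brinkmann and Ziegler~\cite{BZ} found finitely many $f$-vectors
of $3$-spheres which are not $f$-vectors of $4$-polytopes.

We answer both questions with one construction.  It resembles the device by which Joswig
and Witte~\cite{JW} make a product of foldable complexes foldable: a vertex of the product is
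labeled with the \emph{sum} of labels from the two factors.  In their setting, identifying vertices
with equal labels folds the whole product onto one simplex.  Our first factor is a surface that
folds onto a polygon, the second is a path or a cycle, and the labels in the first factor vary from
one polygon to the next.  Identifying equal labels then glues the columns over neighboring polygons
with a shear.  If the labels are chosen well, the result is strongly regular although the surface
is not.

Multiplying a surface of high genus with a path, and then closing the product up to a sphere, is the
method of~\cite{EKZ}, and it is also used in~\cite{AH}.  In those papers the surface is strongly
regular.  Its genus, and thus the cost of closing up, is then much larger than its number of
vertices.  The shear removes this loss.  It is a form of voltage assignment in the sense of Gross
and Tucker~\cite{GT}; in~\cite{EKZ} abelian covers serve the related purpose of making the surface
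itself strongly regular.

Here is the plan.  Section~\ref{sec:chains} describes the surfaces that are our building blocks.
In Section~\ref{sec:sheared} we define their sheared products and give a criterion for strong
regularity.  Shearing a chain of squares along a path then leads to our main result, which is
Theorem~\ref{thm:cubical} below.

\begin{thm*}
  For each fixed $d\ge3$ and $1\le k\le d$, the largest number of $k$-faces of a cubical $d$-sphere
  with at most $n$ vertices is $\Theta(n^2)$.
\end{thm*}

In Section~\ref{sec:fat} we shear a chain of large polygons along a cycle.  This gives strongly
regular $3$-spheres of fatness $\Omega\bigl(N^{1/3}(\log N)^{1/100}\bigr)$; see
Theorem~\ref{thm:fat}.  Hence infinitely many $f$-vectors of $3$-spheres are not $f$-vectors of
$4$-polytopes.  We do not determine the largest possible fatness of spheres.

\section{Chains of Polygons}
\label{sec:chains}

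Let $\Pi$ be a convex polygon with at least four vertices.  Let $M_0,\dots,M_{m-1}$ be non-empty
sets of edges of $\Pi$ such that each $M_a$ is a matching and $M_a\cap M_{a+1}=\emptyset$.  Take
copies $\Pi_0,\dots,\Pi_m$ of $\Pi$, and glue $\Pi_a$ to $\Pi_{a+1}$ by the identity along each edge
in $M_a$.  We call the resulting complex $X$ a \emph{chain} of polygons.  It is \emph{foldable} in
the sense that the obvious map $X\to\Pi$ is bijective on each polygon.  As soon as some $M_a$ has
two edges, $X$ is not strongly regular.

\begin{prop}\label{prop:chain}
  A chain of polygons is a compact, connected, orientable surface, and all its vertices lie on its
  boundary.
\end{prop}

\begin{proof}
  A corner of $\Pi_a$ is glued to the same corner of $\Pi_{a+1}$ along at most one of its two edges,
  and to the same corner of $\Pi_{a-1}$ along at most the other one.  So each vertex link is a path.
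  The surface is connected since no $M_a$ is empty.  Giving $\Pi_a$ the orientation of $\Pi$ for
  even $a$, and the opposite one for odd $a$, orients $X$.
\end{proof}

Two chains will be used.

\begin{exmp}[Square Chain]\label{exmp:square}
  Let $\Pi$ be a quadrilateral with vertices $0,1,2,3$ in cyclic order.  Put $M_a=\{01,23\}$ for
  even $a$ and $M_a=\{12,30\}$ for odd $a$.  This surface has $m+1$ squares and only four vertices.
\end{exmp}

\begin{exmp}[Checkerboard Chain]\label{exmp:checker}
  Let $m\ge4$ be even, and let $\Pi$ have the vertices $0,1,\dots,m$ in cyclic order.  Write $e_j$
  for the edge from $j$ to $j+1$, where $0\le j<m$, and put
  \[ M_a=\{e_j \mid a+j \text{ even}\}\;. \]
  In total $m^2/2$ pairs of edges are glued.  For $0<x<m$ all corners $x$ become one vertex.  The
  corners $0$ of $\Pi_a$ and $\Pi_{a+1}$ are identified for even $a$, and the corners $m$ for odd
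  $a$.  So $X$ has $2m+1$ vertices.

  The $m+1$ copies of the edge from $m$ to $0$ form a path in $\partial X$.  The remaining boundary
  edges are $e_0,e_2,\dots$ in $\Pi_m$ and $e_1,e_3,\dots$ in $\Pi_0$.  They form a second path with
  the same endpoints.  Thus $\partial X$ is one cycle of length $2m+1$.
\end{exmp}

\section{Sheared Products}
\label{sec:sheared}

\subsection{Labels and Shears}

Let $X$ be a chain of polygons.  Let $G$ be either $\ZZ$ or $\ZZ/\ell\ZZ$ with $\ell\ge3$.
Accordingly, let $F$ be the line $\RR$ or the circle $\RR/\ell\ZZ$, subdivided at the points of $G$.
We call $\Pi_a\times F$ the $a$-th \emph{column}.  Its $3$-cells are the prisms $\Pi_a\times[h,h+1]$
with $h\in G$.

A \emph{labeling} assigns an integer $H(a,x)$ to each corner $x$ of each polygon $\Pi_a$.  The
\emph{height} of the vertex $(x,h)$ of the $a$-th column is the sum $H(a,x)+h\in G$.  For $a<a'$ and
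$x\ne x'$ put
\[ \mu(a,a';x,x')\;=\;H(a,x)-H(a,x')-H(a',x)+H(a',x')\;. \]
The labeling is \emph{admissible} for $G$ if
\begin{enumerate}
\item $\mu(a,a';x,x')=0$ whenever $a'=a+1$ and $xx'\in M_a$, and
\item $\mu(a,a';x,x')\notin\{0,\pm1,\pm2\}$, as an element of $G$, in all other cases.
\end{enumerate}

Suppose that $H$ is admissible, and let $e=xx'\in M_a$.  By (1) the number
\[ \sigma(a,e)\;=\;H(a,x)-H(a+1,x) \]
is the same for both endpoints of $e$.  For all $y\in e$ and $t\in F$ we identify the point $(y,t)$
of column $a$ with the point $(y,t+\sigma(a,e))$ of column $a+1$.  Doing this for all $a$ and all
$e\in M_a$ gives the \emph{sheared product} $X\times_HF$.

The identifications preserve heights.  So a vertex of $X\times_HF$ is determined by a vertex of $X$
together with a height, and the same holds for the \emph{vertical} edges, those parallel to $F$.  All
other edges are \emph{horizontal}.  Since the vertex links of $X$ are paths, $X\times_HF$ is a bundle
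over $X$ with fiber $F$ whose transition maps are translations.  In particular, it is an orientable
$3$-manifold with boundary.

A pure complex is strongly regular provided that each facet with its faces is, and that any two
facets meet in a cell.  We will use this several times.

\begin{thm}[Shearing Theorem]\label{thm:shear}
  If $H$ is admissible then $X\times_HF$ is strongly regular.
\end{thm}

\begin{proof}
  Two prisms in one column meet in a cell.  Consider $P=\Pi_a\times[h,h+1]$ and
  $P'=\Pi_{a'}\times[h',h'+1]$ with $a<a'$.  Let $S$ be the set of vertices of $\Pi$ over which $P$
  and $P'$ have a common vertex.  For $x\in S$ we have
  \[ \delta(x)\;:=\;\bigl(H(a,x)+h\bigr)-\bigl(H(a',x)+h'\bigr)\;\in\;\{0,\pm1\}\;. \]
  If $x,x'\in S$ are distinct, then $\mu(a,a';x,x')=\delta(x)-\delta(x')$ lies in $\{0,\pm1,\pm2\}$.
  Admissibility forces $a'=a+1$, $xx'\in M_a$, and $\delta(x)=\delta(x')$.  As $M_a$ is a matching,
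  $S$ has at most two elements.

  If $S=\{x,x'\}$, then $P\cap P'$ is a square over the glued edge $xx'$ for $\delta(x)=0$, and a
  horizontal edge otherwise.  If $S=\{x\}$, then $P\cap P'$ is a vertical edge or a vertex.  If $S$
  is empty, so is $P\cap P'$.
\end{proof}

\begin{exmp}\label{exmp:square_labels}
  For the square chain let
  \[ \bigl(H(a,0),\dots,H(a,3)\bigr)\;=\;\lceil a/2\rceil\,(0,0,4,4)+\lfloor a/2\rfloor\,(0,12,12,0)\;. \]
  Suppose that there are $p$ even and $q$ odd integers in $[a,a')$, so that $|p-q|\le1$ and
  $p+q\ge1$.  Then
  \[ H(a',\cdot)-H(a,\cdot)\;=\;(0,\;12q,\;4p+12q,\;4p)\;. \]
  Up to sign, $\mu$ equals $12q$ on the edges $01$ and $23$, it equals $4p$ on the edges $12$ and
  $30$, and it equals $4p+12q$ and $12q-4p$ on the two diagonals.  All these numbers are multiples
  of~$4$, and the last two do not vanish.  Further, $q=0$ means that $a'=a+1$ with $a$ even, while
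  $p=0$ means that $a'=a+1$ with $a$ odd.  So $H$ is admissible for $\ZZ$.
\end{exmp}

For the checkerboard chain we want a cycle which is as short as possible.  This is a question about
the multiplication table $T_m=\{su\mid 1\le s,u\le m\}$.  Erd\H{o}s~\cite{E} proved that
$|T_m|=m^2(\log m)^{-\delta+o(1)}$ with $\delta=0.086\dots$; see Ford~\cite{F} for the exact order.
We only need that $|T_m|\le m^2(\log m)^{-0.08}$ for large $m$.

\begin{lem}\label{lem:modulus}
  Let $m$ be large, and put $\kappa=(\log m)^{0.03}$.  There is an integer $L$ with
  $m^2/\kappa\le L\le 2m^2/\kappa$ which divides no positive number of the form
  $\lfloor\tau/2\rfloor$ or $\lceil\tau/2\rceil$ with $\tau\in T_m$.
\end{lem}

\begin{proof}
  If an integer $L$ in this range fails, then $\tau=2kL+\varepsilon$ for some $\tau\in T_m$, some
  $\varepsilon\in\{0,\pm1\}$, and some integer $k$ with $1\le k\le\kappa$.  The triple
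  $(\tau,\varepsilon,k)$ determines $L$.  So at most $3\kappa|T_m|\le3m^2(\log m)^{-0.05}$ integers
  fail.  For large $m$ this is less than $m^2/\kappa-1$.
\end{proof}

\begin{exmp}\label{exmp:checker_labels}
  For the checkerboard chain let $H(a,x)=3\lfloor ax/2\rfloor$.  The number $\lfloor ax/2\rfloor$
  counts the integer points $(i,j)\in[0,a)\times[0,x)$ with $i+j$ odd.  Hence, for $x<x'$, the
  number $\mu(a,a';x,x')/3$ counts such points in $[a,a')\times[x,x')$.  This count is
  $\lfloor\tau/2\rfloor$ or $\lceil\tau/2\rceil$, where $\tau=(a'-a)(x'-x)\in T_m$.  It is zero
  exactly if $\tau=1$ and $a+x$ is even, that is, if $a'=a+1$ and $xx'\in M_a$.  With $L$ from
  Lemma~\ref{lem:modulus}, all other values of $\mu$ are non-zero multiples of $3$ in $\ZZ/3L\ZZ$.
  So $H$ is admissible for $\ZZ/3L\ZZ$.
\end{exmp}

The incidences between vertices and prisms in this example imitate the familiar grid of points and
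lines which shows that the Szemer\'edi--Trotter bound is sharp.  Reducing modulo $L$ is what will
take us beyond that bound.

\subsection{Gluing and Cancelling}

Three tools are needed to turn sheared products into spheres.

\begin{lem}\label{lem:glue}
  Let $K$ and $K'$ be strongly regular complexes whose intersection is a common subcomplex $S$.  If
  each cell of $K'$ meets $S$ in a cell, then $K\cup K'$ is strongly regular.
\end{lem}

\begin{proof}
  For cells $f\in K$ and $g\in K'$ the set $f\cap g=f\cap(g\cap S)$ is an intersection of two cells
  of~$K$.
\end{proof}

\begin{lem}\label{lem:fill}
  Let $W$ be a compact PL $3$-manifold, and let $S$ be a strongly regular PL cell decomposition of
  $\partial W$.  Then $S$ extends to a strongly regular decomposition of $W$ in which each cell
  meets $S$ in a cell.
\end{lem}

\begin{proof}
  Write $W$ as the union of a collar $S\times[0,1]$, where $S\times\{0\}=\partial W$, and a copy $W'$
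  of $W$.  Triangulate $W'$ such that each $f\times\{1\}$, for $f\in S$, is a subcomplex.  After one
  barycentric subdivision each $f\times\{1\}$ is a full subcomplex, so that every simplex meets it
  in a simplex.  The simplices of $W'$ together with the cells $f\times\{0\}$ and $f\times[0,1]$
  form the desired decomposition.
\end{proof}

The third tool is \emph{handle cancellation}; see Rourke and Sanderson~\cite[Chapter~6]{RS}.  Attach
a $1$-handle to a PL manifold, and then a $2$-handle whose attaching circle meets the belt sphere of
the $1$-handle transversally in exactly one point.  Then the result is PL homeomorphic to the
original manifold, whatever the framing.

\section{Cubical Spheres}
\label{sec:cubical}

The essential step is the construction of a $3$-ball.

\begin{prop}\label{prop:ball}
  For each $m\ge1$ there is a cubical PL $3$-ball with at most $170m+12$ vertices and with at least
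  $13m^2$ cells in each of the dimensions $1$, $2$, and $3$.
\end{prop}

\begin{proof}
  Let $X$ be the square chain with the labeling from Example~\ref{exmp:square_labels}.  By
  Theorem~\ref{thm:shear} the complex $X\times_H\RR$ is cubical.  Put $r_a=13a+1$, and let $Y$ be the
  subcomplex formed by the boxes
  \[ Z_a\;=\;\Pi_a\times[-r_a,r_a]\;,\qquad 0\le a\le m\;. \]
  The heights of $Z_a$ over the vertex $x$ fill the interval $[H(a,x)-r_a,\,H(a,x)+r_a]$.  Since
  $0\le H(a+1,x)-H(a,x)\le12$, the interval for $a+1$ extends beyond the one for $a$ at both ends.
  This has two consequences.

  First, all vertices of $Y$ belong to $Z_m$, and so there are $4(2r_m+1)=104m+12$ of them.  The
  number of cubes is $\sum_a2r_a\ge13m^2$.  Each square lies in at most two cubes and each
  horizontal edge in at most four.  So there are at least $13m^2$ squares and $13m^2$ edges, too.

  Second, $Z_{a+1}$ meets $Z_0\cup\dots\cup Z_a$ exactly in the two side walls $E_a$ and $E'_a$ of
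  the box $Z_a$ which lie over the edges in $M_a$.  These are disjoint discs.

  \smallskip
  Next we define a ring of squares $R_a$ for $0\le a<m$.  For even $a$ it consists of the top square
  of $Z_a$, the top square of $Z_{a+1}$, and the side squares of $Z_{a+1}$ above $E_a$ and $E'_a$.
  There are $13$ such side squares over the edge $01$ and $17$ over the edge $23$.  So $R_a$ is the
  product of a cycle of length $32$ with an edge.  One boundary cycle lies over the edge $12$, the
  other over $30$.

  For odd $a$ we take the two bottom squares and the side squares of $Z_{a+1}$ below $E_a$ and
  $E'_a$.  Now there is one side square over $12$, and there are $13$ over $30$.  So $R_a$ is the
  product of a cycle of length $16$ with an edge.

  Since the height intervals are strictly nested, the rings are pairwise disjoint.  Each of their
  squares lies in just one cube of $Y$.

  For $k\in\{16,32\}$ let $D_k$ be the following quadrangulated disc.  It has a boundary cycle
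  $v_1,\dots,v_k$, an inner cycle $w_1,\dots,w_k$, and a center $o$.  Its squares are
  $v_iv_{i+1}w_{i+1}w_i$ and $o\,w_{2i}w_{2i+1}w_{2i+2}$, with indices modulo $k$.  This disc is
  strongly regular, and each cell meets its boundary in a cell.  Glue a copy $A_a$ of
  $D_k\times[0,1]$ to $Y$ by identifying $\partial D_k\times[0,1]$ with $R_a$.  This adds
  $2(k+1)\le66$ vertices.  By Lemma~\ref{lem:glue} the complex
  \[ B\;=\;Y\cup A_0\cup\dots\cup A_{m-1} \]
  is cubical, and it has at most $170m+12$ vertices.

  \smallskip
  It remains to show that $B$ is a ball.  Put $B_0=Z_0$ and $B_{a+1}=B_a\cup Z_{a+1}\cup A_a$, so
  that $B_m=B$.  Assume that $B_a$ is a ball.  No square of $E_a$ or $E'_a$ belongs to a ring, and
  so both discs lie in $\partial B_a$.  Hence $Z_{a+1}$ is a $1$-handle attached to $B_a$.  As its
  belt circle we may take the boundary of the vertical cross-section of $Z_{a+1}$ halfway between
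  the two edges in $M_a$.

  The ring $R_a$ lies in the boundary of $B_a\cup Z_{a+1}$, and $A_a$ is a $2$-handle attached along
  it.  The core of $R_a$ crosses the belt circle exactly once, in the top or the bottom square of
  $Z_{a+1}$.  The two handles cancel, and $B_{a+1}$ is a ball.
\end{proof}

\begin{thm}[Cubical Sphere Theorem]\label{thm:cubical}
  Let $d\ge3$.  For all sufficiently large $n$ there is a cubical PL $d$-sphere with at most $n$
  vertices and
  \[ f_k\;\ge\;\frac{4^{2-d}}{2300}\,n^2\qquad\text{for } 1\le k\le d\;. \]
  Conversely, each cubical complex with $n$ vertices satisfies $f_k\le2^{1-k}\binom n2$ for $k\ge1$.
\end{thm}

\begin{proof}
  Let $B$ be the ball from Proposition~\ref{prop:ball} for $m=\lfloor(2^{2-d}n-12)/170\rfloor$.  The
  product $B\times[0,1]^{d-2}$ is a cubical $(d+1)$-ball with at most $n$ vertices.  Its boundary is
  a cubical $d$-sphere.  This sphere contains $f\times g$ for each cell $f$ of $B$ and each face $g$
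  of $[0,1]^{d-2}$ of dimension at most $d-3$.  So $f_k\ge13m^2$ for $1\le k\le d$.  Since
  $170^2/13<2300$, the lower bound follows.

  The upper bound is the usual count of diagonals.  A $k$-cube has $2^{k-1}$ pairs of antipodal
  vertices.  Each such pair determines the cube as the smallest cell containing both vertices.
\end{proof}

\begin{rem}
  Remove the interior of one facet from such a sphere, and insert the remaining ball in place of a
  facet of a cubical $d$-manifold.  By Lemma~\ref{lem:glue} the result is cubical.  So the order
  $\Theta(n^2)$ holds for every compact manifold of dimension $d\ge3$ that has a cubical
  decomposition.  For $d\le2$ the number of facets is linear in $n$ by Euler's formula.
\end{rem}

\section{Fat Spheres}
\label{sec:fat}

Throughout this section $m$ is large and even, and $X$ is the checkerboard chain with the labeling
from Example~\ref{exmp:checker_labels}.  Let $\kappa$ and $L$ be as in Lemma~\ref{lem:modulus}, put
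$\ell=3L$, and let
\[ Y\;=\;X\times_H(\RR/\ell\ZZ)\;. \]
This circle bundle is strongly regular by Theorem~\ref{thm:shear}.  It has $(2m+1)\ell$ vertices,
$(m+1)\ell$ prisms, and at least $m^2\ell/2$ edges.  We will turn it into a sphere with $O(m^2)$ Dehn
surgeries, each of which costs a bounded number of cells.

\subsection{Small Solid Tori}

Let $0\le a<m$, and suppose that both $e_j$ and $e_{j+2}$ belong to $M_a$.  The chord from $j$ to
$j+3$ cuts a quadrilateral $Q_j$ off the polygon $\Pi$.  Put $\sigma=\sigma(a,e_j)$.  Then
\[ \sigma-\sigma(a,e_{j+2})\;=\;\mu(a,a+1;j,j+2)\;=\;3\;. \]
For $h\in\ZZ/\ell\ZZ$ consider the cube $Q_j\times[h,h+1]$ in column $a$ and the stack of four cubes
$Q_j\times[h+\sigma-3,\,h+\sigma+1]$ in column $a+1$.  These two balls meet in two disjoint squares,
one over $e_j$ and one over $e_{j+2}$.  As $Y$ is orientable, their union $U_{a,j}$ is a solid
torus.  It has a core which passes once over $e_j\in M_a$, once over $e_{j+2}\in M_a$, and over no
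other edge of $X$.

Each $U_{a,j}$ occupies an interval of length $1$ in the second factor of column $a$ and an interval
of length $4$ in that of column $a+1$.  We choose the values of $h$ one at a time so that, in each
column, all these closed intervals are disjoint.  This is possible because the two columns carry at
most $2m$ other intervals, each of them excludes at most nine values of $h$, and $\ell>18m$.

Now cut each prism that contains a cube of some $U_{a,j}$ into this cube and the rest.  The cut also
divides the top and the bottom polygon of the prism along a chord.  Call the resulting complex $Y'$.

\begin{lem}\label{lem:cut}
  The complex $Y'$ is strongly regular.
\end{lem}

\begin{proof}
  Each $3$-cell of $Y'$ is a prism, possibly with a chord drawn in its top or bottom polygon.  So
  its faces form a strongly regular complex.  Since the chosen intervals are disjoint, two $3$-cells
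  in one column meet in the empty set, a chord, a vertical square, or an undivided horizontal
  polygon.  All these are cells.

  Two $3$-cells in different columns lie in two prisms of $Y$.  These prisms meet in a cell $f$ of
  their side walls, and $f$ has not been subdivided.  Each of the two $3$-cells meets $f$ in a face
  of $f$, and hence their intersection is a face of $f$.
\end{proof}

\subsection{Closing Up}

Let $E$ be the disc bundle over $X$ obtained by coning off each fiber of $Y$.  The closed
$3$-manifold $\partial E$ is the union of $Y$ and the solid torus $V$ which lies over the cycle
$\partial X$.

We decompose $V$ as follows.  For each vertex $v$ of $\partial X$ let $o_v$ be the center of the disc
over $v$.  For each square of $\partial Y$, lying over an edge $vw$ of $\partial X$, take the
triangular prism formed by this square and the edge $o_vo_w$.  Two such prisms over the same edge
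$vw$ meet in $o_vo_w$ or in a quadrilateral.  Prisms over different edges meet in a face of a single
fiber disc, or not at all, because $\partial X$ is a cycle of length $2m+1\ge3$.  Each cell of $V$
meets $\partial Y$ in a cell.  So, by Lemma~\ref{lem:glue}, $Y'\cup V$ is a strongly regular
decomposition of $\partial E$.

Finally, remove the interior of each $U_{a,j}$.  Glue in a new solid torus whose meridian is a
longitude of $U_{a,j}$, decomposed as in Lemma~\ref{lem:fill}.  The complexes $U_{a,j}$ consist of
five cubes each, and so they fall into a bounded number of isomorphism types.  We fix one filling
for each type.  Then each replacement adds a bounded number of cells.  By Lemma~\ref{lem:glue} the
resulting complex $\Sigma_m$ is strongly regular.

\begin{prop}\label{prop:sphere}
  The complex $\Sigma_m$ is a PL $3$-sphere.
\end{prop}

\begin{proof}
  Push the glued edges of $X$ slightly apart near their endpoints.  By Proposition~\ref{prop:chain}
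  they become disjoint proper arcs.  From each $M_a$ discard the first edge.  Cutting $X$ along the
  remaining arcs leaves $m+1$ polygons glued in a row, which is a disc.  Hence $E$ is a $4$-ball with
  one $1$-handle for each remaining arc, and the belt sphere of this handle is the part of
  $\partial E$ over the arc.  The remaining arcs are the edges $e_{j+2}\in M_a$ with $e_j\in M_a$.
  So the $1$-handles correspond bijectively to the solid tori $U_{a,j}$.

  By construction $\Sigma_m$ is the boundary of the $4$-manifold obtained from $E$ by attaching a
  $2$-handle along each $U_{a,j}$.  The core of $U_{a,j}$ meets the belt sphere of $e_{j+2}\in M_a$
  transversally in one point.  Apart from this it meets at most the belt sphere of $e_j\in M_a$.

  Fix $a$, and let $j$ be maximal.  Then no other attaching circle runs over the $1$-handle of
  $e_{j+2}\in M_a$.  So this $1$-handle and the $2$-handle of $U_{a,j}$ may be attached last, and
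  they cancel.  Continuing with decreasing $j$, and doing so for each $a$, we cancel all handles.
  The $4$-manifold is a ball, and its boundary is a sphere.
\end{proof}

\begin{thm}[Fatness Theorem]\label{thm:fat}
  There is a constant $c>0$ and a sequence of strongly regular $3$-spheres with
  $N=f_0+f_3\to\infty$ whose fatness is at least $c\,N^{1/3}(\log N)^{1/100}$.
\end{thm}

\begin{proof}
  We take the spheres $\Sigma_m$.  The complex $Y\cup V$ has $O(m\ell)$ vertices and $3$-cells.
  Cutting and surgery add $O(m^2)$ further cells, and $\ell\ge m$.  So $N=O(m\ell)=O(m^3/\kappa)$.

  No edge of $Y$ is lost, since all edges of $U_{a,j}$ lie on its boundary.  Therefore
  $f_1\ge m^2\ell/2$, and the fatness is $\Omega(m)$.  Now $m=\Omega\bigl((\kappa N)^{1/3}\bigr)$ and
  $\kappa=(\log m)^{0.03}=\Omega\bigl((\log N)^{0.03}\bigr)$, which gives the claim.
\end{proof}

\begin{cor}\label{cor:fvectors}
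  Infinitely many $f$-vectors of strongly regular $3$-spheres are not $f$-vectors of convex
  $4$-polytopes.
\end{cor}

\begin{proof}
  By~\cite{ES} a $4$-polytope has $O\bigl((f_0f_3)^{2/3}+f_0+f_3\bigr)$ vertex-facet incidences.  A
  facet has fewer than three times as many edges as vertices, and $f_2=f_1-f_0+f_3$.  So the fatness
  of a $4$-polytope is $O(N^{1/3})$.  For large $m$ the fatness of $\Sigma_m$ exceeds this bound.
\end{proof}

\begin{rem}
  The choice $L=m^2$ is admissible without any number theory, and it already gives spheres of
  fatness $\Omega(N^{1/3})$.  Lemma~\ref{lem:modulus} is needed only to pass the bound for
  polytopes.
\end{rem}

\section{Further Remarks and Two Problems}

The fatness of a strongly regular $3$-sphere is $O(N^{1/2})$.  To see this, let $d_v$ be the number
of $3$-cells at the vertex $v$, and put $I=\sum_vd_v$.  Two $3$-cells share at most two vertices
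unless they share a $2$-cell.  Each $3$-cell has fewer than three times as many edges as vertices.
So $f_1\le3I$, and the numbers of vertices of all $2$-cells add up to at most $3I$.  Therefore
\[ \frac{I^2}{2f_0}-\frac I2\;\le\;\sum_v\binom{d_v}2\;\le\;f_3^2+3I\;, \]
and hence $I=O(N^{3/2})$.

\begin{prob}
  Are there strongly regular $3$-spheres of fatness $N^{\alpha}$, for arbitrarily large $N$, with a
  fixed $\alpha>1/3$?
\end{prob}

Theorem~\ref{thm:cubical} says nothing about convex realizations, and the upper bound problem for
cubical polytopes remains open.

\begin{prob}
  Are there $d$ and $\varepsilon>0$ such that, for arbitrarily large $n$, some cubical $d$-polytope
  with $n$ vertices has $n^{1+\varepsilon}$ facets?
\end{prob}

\begin{thebibliography}{99}

\bibitem{AH} S.~Avvakumov and A.~Hubard, \emph{Cubulating the sphere with many faces}, preprint,
  2025.

\bibitem{BBC} E.~K. Babson, L.~J. Billera, and C.~S. Chan, \emph{Neighborly cubical spheres and a
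    cubical lower bound conjecture}, Israel J. Math. \textbf{102} (1997), 297--315.

\bibitem{BZ} P.~Brinkmann and G.~M. Ziegler, \emph{Small $f$-vectors of $3$-spheres and of
    $4$-polytopes}, Math. Comp. \textbf{87} (2018), 2955--2975.

\bibitem{ES} H.~Edelsbrunner and M.~Sharir, \emph{A hyperplane incidence problem with applications
    to counting distances}, Applied Geometry and Discrete Mathematics, DIMACS Ser. Discrete Math.
  Theoret. Comput. Sci., vol.~4, Amer. Math. Soc., 1991, pp.~253--263.

\bibitem{EKZ} D.~Eppstein, G.~Kuperberg, and G.~M. Ziegler, \emph{Fat $4$-polytopes and fatter
    $3$-spheres}, Discrete Geometry (A.~Bezdek, ed.), Dekker, 2003, pp.~239--265.

\bibitem{E} P.~Erd\H{o}s, \emph{An asymptotic inequality in the theory of numbers} (Russian),
  Vestnik Leningrad. Univ. \textbf{15} (1960), no.~13, 41--49.

\bibitem{F} K.~Ford, \emph{The distribution of integers with a divisor in a given interval}, Ann. of
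  Math. (2) \textbf{168} (2008), 367--433.

\bibitem{GT} J.~L. Gross and T.~W. Tucker, \emph{Topological Graph Theory}, Wiley, 1987.

\bibitem{JW} M.~Joswig and N.~Witte, \emph{Products of foldable triangulations}, Adv. Math.
  \textbf{210} (2007), 769--796.

\bibitem{JZ} M.~Joswig and G.~M. Ziegler, \emph{Neighborly cubical polytopes}, Discrete Comput.
  Geom. \textbf{24} (2000), 325--344.

\bibitem{RS} C.~P. Rourke and B.~J. Sanderson, \emph{Introduction to Piecewise-Linear Topology},
  Springer, 1972.

\bibitem{Z} G.~M. Ziegler, \emph{Face numbers of $4$-polytopes and $3$-spheres}, Proceedings of the
  International Congress of Mathematicians (Beijing, 2002), vol.~III, Higher Ed. Press, 2002,
  pp.~625--634.

\end{thebibliography}

\end{document}
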